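\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conj}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\pt}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1}}

\begin{document}

\title{Zieve's conjecture on the Hurwitz problem\\ holds in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Zieve conjectured that a candidate branch datum over the sphere is realizable whenever the entries of each of its partitions have no common factor and the datum is not of Euclidean type. We prove this in every sufficiently large degree, for all genera and any number of branching points. The main tool is a $p$-adic gluing theorem: a datum of degree $d$ is realizable if a suitable portion of it, of degree $d-p$ for a prime $p>d/2$, can be realized. The data for which we find no such portion are realized by plane graphs, or by spherical and Euclidean cone structures.
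\end{abstract}

\noindent
Consider a branched cover of degree $d$ of the sphere $S$ by the closed orientable surface $g\cdot T$ of genus $g$. Over each of its $n$ branching points the local degrees make up a partition $\pi_j$ of $d$. The lengths of these partitions obey the Riemann-Hurwitz formula
\begin{equation}\label{RH}
\ell(\pi_1)+\ldots+\ell(\pi_n)=(n-2)d+2-2g.
\end{equation}
A symbol $\calD=(g\cdot T,S,d,n;\pi_1,\ldots,\pi_n)$ satisfying~(\ref{RH}) is a \emph{candidate branch datum}, or simply a \emph{datum}. It is \emph{realizable} if it comes from a cover, and \emph{exceptional} if it does not. Telling the two kinds apart is the Hurwitz existence problem, surveyed in~\cite{Pe}.

\paragraph{Notation}
Unordered arrays are written $\pt{\,\cdot\,}$, and $m^*$ stands for an unspecified number of copies of $m$.

\paragraph{Some results from the literature}
Data with a short partition are well understood. Length one is treated in~\cite{Th,EKS}. Length two was settled by Pakovich~\cite{Pa} for $g=0$ and by Baroni and Petronio~\cite{BP} in general. We only need the following consequence.

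\begin{thm}\label{short}
A datum is realizable if some $\pi_j$ has length $1$, or if some $\pi_j$ has length $2$ and $\gcd(\pi_i)=1$ for all $i$.
\end{thm}

We also use a theorem of Boccara~\cite{Bo} and Zannier~\cite{Za}.

\begin{thm}\label{BZ}
A datum $(S,S,d,3;\pi_1,\pi_2,\pt{m,1^*})$ is realizable if and only if $mk\leqslant d$, where $k$ is the greatest common divisor of all the entries of $\pi_1$ and $\pi_2$.
\end{thm}

Song, Wen and Zhang~\cite{SWZ} recently proved the conjecture of~\cite{EKS} that every datum of prime degree is realizable. In composite degree there are many exceptions, see~\cite{PP,Pa2}. Those with $n=3$ have been listed by computer up to degree $31$ in~\cite{Wa}.

\paragraph{Zieve's conjecture}
Call $\calD$ \emph{admissible} if
\[
\gcd(\pi_j)=1\ \text{ for all }j,\qquad\qquad \sum_{j=1}^n\Big(1-\frac1{\operatorname{lcm}(\pi_j)}\Big)\neq2 .
\]
The data violating the second condition are covers between Euclidean orbifolds, and they are analyzed in~\cite{PP}. The next statement, which implies the prime-degree conjecture, is recorded in~\cite[Section~3.9]{Pe}.

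\begin{conj}[Zieve]
Every admissible datum is realizable.
\end{conj}

Liu, Sun, Xu, Ye and Zhou~\cite{LS} showed that, in each fixed degree, it suffices to treat $n=3$. We prove that \emph{the conjecture is true in every degree larger than an absolute constant} (Theorem~\ref{main}). We do not compute the constant, so the conjecture remains open in finitely many degrees.

\paragraph{Conventions on sequences}
From now on $n=3$ and the branching points are $0,1,\infty$. We will argue on a sequence of data with $d\to\infty$, passing to subsequences without notice. A sequence is called realizable if infinitely many of its terms are. The letter $\varepsilon$ denotes a positive constant, independent of the term, which may change from line to line.

\medskip

Section~\ref{glue:sec} contains the gluing theorem. Sections~\ref{plane:sec} and~\ref{geom:sec} give direct constructions, by plane graphs and by cone structures respectively. In Section~\ref{statement:sec} we state the main result and reduce most of it to a congruence condition. The proof is completed in Section~\ref{proof:sec}.

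\section{Pieces and gluing at a prime}\label{glue:sec}

\begin{defn}
A \emph{piece} of $\calD$ is a possibly disconnected cover $X\to S$, unbranched outside $0,1,\infty$, with some points over $0,1,\infty$ \emph{marked}. We require the local degrees at the unmarked points over the $j$-th branching point to form a sub-array of $\pi_j$, and we say that these entries are \emph{used}. The \emph{cost} of $X$ is $\sum(g_c+\max(0,k_c-1))$, where the components of $X$ have genera $g_c$ and $k_c$ marked points.
\end{defn}

\begin{thm}\label{glue}
Suppose that $\calD$ has a piece of degree $e\geqslant1$ and cost at most $g$. If $p=d-e$ is a prime, $p>e$, and $p$ is not an entry of any $\pi_j$, then $\calD$ is realizable.
\end{thm}

In all the applications $p$ is chosen among unboundedly many primes larger than $d/2$, so we will not mention the last condition again.

The idea of realizing data by covers with inseparable reduction comes from~\cite{SWZ}, which treats $d=p$ using Wewers' theory~\cite{We}. We patch directly, which lets us attach the piece. Of the three lemmas below, the first is a case of a result of Henrio~\cite{He}, and the third is a form of a theorem of Brezner and Temkin~\cite{BT}.

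\begin{lemma}\label{moments}
Let $r_1,\ldots,r_n$, with $n\geqslant2$, be elements of an algebraically closed field. Suppose that their sum is zero and that no proper non-empty subfamily has sum zero. Then there are distinct $a_i$ and $c\neq0$ with $\sum r_i/(u-a_i)=c/\prod(u-a_i)$.
\end{lemma}

\begin{proof}
The homogeneous equations $\sum r_ia_i^q=0$, for $1\leqslant q\leqslant n-2$, have a non-zero solution with $a_n=0$. Suppose the $a_i$ take only $n'<n$ values. Then $n'\geqslant2$, and the Vandermonde determinant for $0\leqslant q<n'$ shows that the $r_i$ attached to any one value have sum zero, which is excluded. So the $a_i$ are distinct, and $\sum r_i/(u-a_i)=O(u^{-n})$ at infinity.
\end{proof}

\begin{lemma}\label{form}
Let $n_1,n_2,b_1,\ldots,b_s\geqslant2$ have sum at most $p$. There are distinct $t_l\in\overline{\mathbb F}_p\setminus\{0,1\}$ such that
\[
\omega=z^{-n_1}(z-1)^{-n_2}\textstyle\prod_l(z-t_l)^{-b_l}\,dz
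\]
has residue zero at each $t_l$ and is not exact.
\end{lemma}

\begin{proof}
In characteristic $p$, a form $dz/A(z)$ with $\deg A=N\leqslant p$ and at least two distinct poles has a non-zero residue. Otherwise it would be $dR$, with $R$ of degree at most $N-2$ and vanishing at infinity to order at least $N-1$.

Over $\C$, prescribe at least two poles on the sphere, none of them simple. Then every non-zero vector with sum zero is the vector of residues of a form with a single zero~\cite{GT1}. Hence over $\C_p\cong\C$ there are distinct $t_l\neq0,1$ at which $\omega$ has residue zero.

Take the smallest disc containing two given poles, rescale it to the unit disc, normalize $\omega$ and reduce. The reduction has a non-zero residue, hence two of them. So $0$ and $1$ lie in different residue classes of this disc. It follows that the $t_l$ are integral and that all the poles have distinct reductions.
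\end{proof}

In the next lemma functions are analytic on the circle $|x|=1$ over $\C_p$, and \emph{small} means of norm less than $1$.

\begin{lemma}\label{normal}
Let $p\nmid m$ and $|p|<|c|<1$. Suppose $f=x^p+\text{small}$ and $f'=cm\,x^{m-1}(1+\text{small})$. Then $f$ becomes $f_0=x^p+cx^m$ after composition on both sides with automorphisms that reduce to the identity.
\end{lemma}

\begin{proof}
Write the terms of $f$ with exponent divisible by $p$ as $\varphi(x^p)$. Replacing $f$ by $\varphi^{-1}\circ f$ we get $f=f_0+E$ with $|E|<|c|$. Put $\sigma=-E/(cm\,x^m)=\sum\sigma_ix^i$ and $\tau(y)=y(1+\sum\sigma_i^py^i)$. Then
\[
|f(x(1+\sigma))-\tau(f_0(x))|\leqslant\max(|p\sigma|,|c\sigma^2|)=|E|\cdot\max(|p/c|,|E/c|).
\]
Iterating, the errors tend to zero geometrically and the automorphisms converge.
\end{proof}

Multiplying $x$ and $y$ by constants changes $c$ by an arbitrary unit. So $m$ and $|c|$ determine $f$ up to isomorphism.

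\begin{proof}[Proof of Theorem~\ref{glue}]
\textsc{Step 1: preparing the piece.}
Let $R_j$ consist of the unused entries of $\pi_j$, together with $-\mu$ for each marked point of local degree $\mu$ over the $j$-th branching point. Its sum is $p$. Formula~(\ref{RH}) for $\calD$ and for the components of $X$ gives
\[
\textstyle\sum_j\ell(R_j)=p+2-2s,\qquad s=g-\sum(g_c+k_c-1).
\]
By hypothesis $s$ is at least the number of components without marked points.

Suppose that some $R_j$ has a minimal non-empty sub-array $J$ with sum zero. Apply Lemma~\ref{moments} to $J$ over $\C$. Apart from its zeros and poles, $\prod(u-a_i)^{r_i}$ can only ramify at $\infty$, where it has local degree $\nu=\ell(J)-1$. Remove from $X$ small discs around the marked points occurring in $J$, and glue in the preimage of a large disc under this function. The positive entries of $J$ are now used. We call the point $\infty$ a \emph{socket} of degree $\nu$, and we delete $J$ from $R_j$. Repeat this as long as possible. Then choose $s$ ordinary points as sockets of degree $1$, so that every component has a marked point or a socket. With $n_j=\ell(R_j)$ we now have
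\begin{equation}\label{count}
n_1+n_2+n_3+\textstyle\sum_l(\nu_l+1)=p+2 .
\end{equation}
The negative entries of $R_j$ total at least $-e>-p$. Hence no proper non-empty sub-array of $R_j$ has sum divisible by $p$. Also $n_j\geqslant2$, since $p$ is not an entry.

\step{Step 2: a lift of the Frobenius map.}
Take $\omega$ from Lemma~\ref{form} with $b_l=\nu_l+1$, and let $\eta=z^p(z-1)^p\omega$. This form has no residues and is not exact. Its polynomial part has degree $p-2+n_3<2p-1$. After scaling, therefore, $\eta=z^{p-1}dz+dH$, where $H$ has poles only at the $t_l$ and at $\infty$. Lift $H$ and the $t_l$ to the Witt vectors, and put $F=z^p+pH$.

Fix $r<1$ in $|\C_p^*|$, close to $1$. Let $V$ be $\PP^1$ minus the open discs of radius $r$ about $0,1,\infty$ and the $t_l$. Let $U$ be $\PP^1$ minus the open discs of radius $r^p$ about $0,1,\infty$ and the $t_l^p$. Since $dF/p$ reduces to $\eta$, the map $F:V\to U$ is finite and \'etale of degree $p$. On each boundary circle, rescaled to radius $1$, it has the shape required in Lemma~\ref{normal}, with $|c|=|p|r^{m-p}$. Here $m=p+1-n_j$ at the $j$-th branching point (we use $1/z$ and $1/F$ at $\infty$), and $m=-\nu_l$ at $t_l$.

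\step{Step 3: closing the circles.}
For the $j$-th branching point, apply Lemma~\ref{moments} to $R_j$ modulo $p$, lift the $a_i$ to the Witt vectors, and put $h=\prod(u-a_i)^{r_i}$. The numerator of $h'/h$ has degree $n_j-1$ and is congruent to a non-zero constant modulo $p$. For $t_l$, put $h=u^p+u^{-\nu_l}$.

In both cases define $\rho>1$ by $\rho^{m-p}=|p|r^{m-p}$. Then $h$ is a finite map from $\{|u|\leqslant\rho,\ |h|\leqslant\rho^p\}$ to the disc of radius $\rho^p$. Since $\rho^{p-m}<1/|p|$, it ramifies only at its multiple zeros. In the first case the orders of the zeros are the positive entries of $R_j$. In the second case the zeros are simple.

On $|u|=\rho$ the map $h$ has the same $m$ and $|c|$ as $F$. By Lemma~\ref{normal} we can glue its source to $V$ and its target to $U$, compatibly with the maps. The glued target has the same semistable reduction as before, so it is a projective line. The source still has one free boundary circle for each marked point and each socket. On that circle $h$ is a Kummer cover, of degree $\mu$ or $\nu_l$, less than $p$.

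\step{Step 4: attaching the piece.}
Realize the cover of Step 1 over $\C_p$, with its sockets over the points $t_l^p$. Its monodromy group has order prime to $p$, because $e<p$, and its branching points have distinct reductions. So it has good reduction~\cite[Expos\'e~XIII]{SGA}, and over each residue disc it is a disjoint union of maps $z\mapsto z^\mu$.

Restrict it to $U$. Glue the boundary circles that surround marked points and sockets to the free circles of Step 3. Close each other circle by the Kummer cover of the new disc that is branched at its centre.

We obtain a connected finite cover of $\PP^1$. It is branched only over three points, with partitions $\pi_1,\pi_2,\pi_3$. It is algebraic by rigid GAGA, and $\C_p\cong\C$.
\end{proof}

\section{Plane graphs}\label{plane:sec}

In this section $g=0$. A vertex of valence $2o+2$ or $2o+1$ is said to have \emph{order} $o$.

\paragraph{Chords}
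Take $D>0$ and two lists of positive integers, called upper and lower. Their partial sums in $(0,D)$ are the upper and lower \emph{events}. Assume that no number is an event of both kinds, and that two events of the same kind differ by at least $6$. Write the events as $e_1<\ldots<e_s$, and put $e_0=0$ and $e_{s+1}=D$. The $i$-th \emph{gap} is $[e_i,e_{i+1}]$, and $w_i$ is its length.

Given $\delta_0,\ldots,\delta_s\geqslant0$, put $u_i=\delta_0+\ldots+\delta_{i-1}$ and $U=u_{s+1}$. View $\mathbb R/D\Z$ as the equator of the sphere. For each event $e_i$ draw a chord, in the hemisphere of its kind, from the \emph{pivot} $u_i$ to the \emph{foot} $u_i-e_i$. There is one exception: if $0<i<s$ and $w_i=\delta_i=1$, then $e_i$ and $e_{i+1}$ first \emph{exchange} their pivots.

\begin{lemma}\label{chords}
Suppose that $\delta_i\leqslant\max(1,w_i-3)$ for $0<i<s$. For $i=0,s$ suppose that $\delta_i<w_i$, and that $\delta_i<w_i-1$ if there is an exchange in the neighbouring gap. Then the feet are distinct and lie outside $[0,U]$, and the chords of each hemisphere are nested. Collapsing the chords gives regions whose lengths are the entries of the lists. The arc $[u_i,u_{i+1}]$ borders the two regions that cover the $i$-th gap.
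\end{lemma}

\begin{proof}
Before the exchanges, consecutive feet are at distance $w_i-\delta_i$. This vanishes only where an exchange occurs. There the two events have different kinds, and the exchange moves the two feet by $1$ in opposite directions. A neighbouring gap with $0<i<s$ has $w_i\geqslant5$, so $w_i-\delta_i\geqslant3$. Hence the feet end up strictly monotone, while the pivots of each kind stay monotone. The other assertions follow.
\end{proof}

A \emph{petal} of length $a$ is a loop attached at a vertex inside a region, its \emph{host}. It bounds a new region of length $a$ and lengthens the host by $a$.

Suppose each entry $b$ of the lists is to host $j\leqslant b/10$ petals. All but two of the gaps it covers have length at least $6$. This gives $\sum\max(0,w_i-4)\geqslant2j$, the sum being over these gaps. Each gap is covered at most twice. By Hall's theorem we can place every petal in a gap covered by its host, with at most $\max(0,w_i-4)$ petals in the $i$-th gap.

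The events and the petals, in their order along $[0,D]$, are the \emph{slots}. Take a list of vertices whose prescribed orders add up to the number of slots. Put them at the points $0,1,\ldots,U$, and deal the slots to them in order. This defines the $\delta_i$. If vertices of order zero occur only at the ends of the list, then $\delta_i\leqslant\max(1,w_i-3)$ for $0<i<s$. After collapsing the chords and attaching the petals, each vertex has its prescribed order.

\paragraph{Two partitions with few small entries}

\begin{prop}\label{cyclic}
Suppose that the entries of $\pi_1$ and $\pi_2$, taken together, have no common factor. Suppose that for $\{i,j\}=\{1,2\}$ the number of entries of $\pi_i$ less than $6$ is at most $\sum_{m\in\pi_j}\lfloor m/15\rfloor$. Then $(S,S,d,3;\pi_1,\pi_2,\pi_3)$ is realizable.
\end{prop}

\begin{proof}
We construct the preimage of a circle that passes through the third branching point and separates the other two. This is a connected plane graph with checkerboard-coloured regions of lengths $\pi_1$ and $\pi_2$, and with vertices of orders $m-1$ for $m\in\pi_3$.

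Make each entry less than $6$ a petal. Host it in an entry $m$ of the other partition, with at most $m/15$ petals on $m$, and shorten the hosts accordingly. Split the remaining entries into minimal \emph{groups} having the same sum in both partitions. However we order a group, it gives two lists without common events.

A group realizes any list of orders with the right sum, with consecutive vertices adjacent, if its zeros form an initial and a final segment of length at most $2$. Indeed $\delta_0\leqslant w_0-2$ and $\delta_s\leqslant w_s-2$, or $U<D$ if $s=0$. It also realizes the list $(1,0,o)$. If the first slot is a petal, Lemma~\ref{chords} applies. Otherwise $e_1$ has pivot $0$ and all other events have pivot $2$. Two feet then coincide only if $e_2=e_1+2$, and exchanging the pivots of $e_1$ and $e_2$ cures this.

Now restore the petals and the original lengths. Order the groups so that the last ones form a minimal family whose entries have no common factor. Consider a final segment of at least two groups, with $N$ entries, degree $D$ and greatest common divisor $k$. Its entries are at least $6$ on average, so $N\leqslant D/3$. If $k>1$, minimality shows that the greatest common divisor of each of its groups is at least $2k$, so $N\leqslant D/k$. By Theorem~\ref{BZ} the segment is realized by a graph with a single vertex of positive order. One of its loops has length at least $3$.

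\emph{We claim that a final segment with $N$ entries realizes every list of orders $o_1\leqslant o_2,o_3,\ldots$ with sum $N-2$ and $o_j>0$ for $j\geqslant3$, with the first two vertices adjacent.} We have seen this if there is one group, or if at most one order is positive. Otherwise we use induction on the number of groups.

Set aside one unit from each of the last two orders, and deal the slots of the first group to the other units in order. Let $E,E'$ be the first two vertices left incomplete. They are consecutive. Realize the first group with the list of vertices up to $E'$. If $E$ received nothing, $E'$ received something, and $E$ is not one of the first two vertices, swap $E$ and $E'$ beforehand. The list then has one of the shapes allowed above.

Suppose $E$ and $E'$ lack $o$ and $o'$ units. By induction, realize the other groups with the orders $o-1$ and $o'-1$, followed by the untouched ones. Slit the first sphere along the edge $EE'$, and the second along the edge between its first two vertices. Glue crosswise, reflecting one sphere if necessary. The regions do not change, and $E$ and $E'$ are completed.
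\end{proof}

\paragraph{Dessins d'enfant}
In the rest of this section we build dessins. These are connected bipartite plane graphs whose valences are $\pi_1$ and $\pi_2$ and whose regions have lengths $\pi_3$, an edge having length $1/2$. It suffices to get the regions and the non-bivalent vertices right. Formula~(\ref{RH}) reads
\begin{equation}\label{faces}
2\ell(\pi_3)=4-4g+\textstyle\sum_{m\in\pi_1,\pi_2}(m-2).
\end{equation}

\begin{lemma}\label{giant}
A datum with $g=0$ is realizable if $\pi_1$ or $\pi_2$ has an odd entry and each of them has at least $d-\max(\pi_3)$ entries $2$.
\end{lemma}

\begin{proof}
There are at least two odd entries. By~(\ref{faces}) we can subtract $2$ from a valence $\ell(\pi_3)-1$ times, keeping all valences positive. Regard all regions but the largest as petals at these vertices, and delete them. What is left is a datum with one region. Realize it by Theorem~\ref{short} and restore the petals.
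\end{proof}

Fix $K\in\{6,9\}$, and call an entry of $\pi_3$ \emph{short} if it is less than $K$.

\begin{prop}\label{twoodd}
Consider a sequence of data with $g=0$ in which $\pi_1$ and $\pi_2$ have exactly one odd entry each. It is realizable in the following two cases.
\begin{enumerate}
\item[(a)] There is $w\in\pi_3$ smaller than every other non-short entry, and the largest other entry $v$ is not short. Either no entry besides $w$ is short, or the short entries total $o(d)$ and the entries $\geqslant K+9$ other than $v$ total at least $\varepsilon d$.
\item[(b)] No entry of $\pi_3$ is short, and some entry is not a multiple of the smallest.
\end{enumerate}
In case (a) we can arrange that the boundary of the region $w$ has either at most one non-bivalent vertex of each colour, or five consecutive bivalent vertices. The degree need not be large if no entry besides $w$ is short.
\end{prop}

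\begin{proof}
Let $x\geqslant y$ be the odd entries, and call black the colour of $x$. If $x=y$ and there are even valences larger than $2$, choose the colours so that one of these is black. Put $j=(y-1)/2$.

In case (b) let $z$ be the smallest entry that is not a multiple of $\min(\pi_3)$. Take $w=\min(\pi_3)$ if at most $j+1$ entries are smaller than $z$, and $w=z$ otherwise. Again $v$ is the largest other entry.

\step{Step 1: the lists.}
Let $Y$ consist of the $j$ smallest entries other than $w$ and $v$. Write $|Y|$ for their sum, and put $\lambda=\max(5,\max Y)$. The remaining short entries other than $w$ become petals. Let $m'$ be the smallest non-short entry outside $Y$ and different from the entry $w$.

If there are petals, we host them in $w$ when $w\geqslant\varepsilon d$. Otherwise we host them in the entries $\geqslant K+9$ other than $w$ and $v$, sparing $m'$ if $m'<2w$. A host $m$ takes at most $m/(K+9)$ petals. Once shortened, it keeps more than half of its length, and at least $10$ per petal.

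Leave out $Y$, $v$ and the petals, and write the other entries as $r_1=w,r_2,\ldots,r_s$. After $r_1$ the order is increasing, except that $m'$ comes second if $m'<2w$. Put $r_1$ in the upper list, and each later $r_i$ in the list with the smaller sum.

The two sums are never equal. Indeed, once their difference is positive and smaller than the next entry, it remains so. This happens after $r_2$, unless $w=z$. In that case it happens when the lower sum passes $z$. This sum cannot equal $z$, because its terms smaller than $z$ are multiples of $\min(\pi_3)$ and there is at least one such term.

Put $2D=\sum r_i+|Y|+v$, which is odd. Stop the process after $r_i$ and append all the later entries to the longer list. The sum $L_i$ of that list decreases with $i$, by steps of at most $v$. Moreover $L_1>D-v$ and $L_s<D$. So we can stop with
\[
D-v<L_i<D.
\]
The only exception is $w=z>d/2$. Then we interchange the names $w$ and $v$ and put all the $r_i$ in the upper list, which gives the same inequalities.

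\step{Step 2: all vertices but $y$.}
List the even valences larger than $2$, white before black, and then $x$. By~(\ref{faces}) their orders add up to the number of slots. Apply the chord construction with two changes. Consecutive vertices of different colours are placed at distance $1/2$. The equator is replaced by the segment $[U-D,U]$, with $x$ at $U$ and $y$ at $U-D$.

The condition of Lemma~\ref{chords} at $i=0$ holds. If $x>1$ then $\delta_s=0$. An exchange next to the last gap forces $w_s\geqslant(v-1)/2\geqslant5/2$. So the condition at $i=s$ can only fail when $x=y=1$, $\delta_s=1$ and $w_s=1/2$. In that case let the last chord pass around $y$ and land on its neighbour from the other side. The sums of the lists differ by $v-1\geqslant5$, so no other foot is there.

We now have all the regions except $v$ and those of $Y$. In their place is one region $R$ of length $|Y|+v$.

\step{Step 3: the vertex $y$.}
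Walk from $y$ along $\partial R$, on the side of the shorter list. Join $y$ by chords to the white vertices whose distances are the partial sums of $Y$. These vertices are distinct, because $\partial R$ runs twice only over an arc of length at most $w_s<v$ at $y$. If they are bivalent, collapsing the chords gives the dessin.

Let $e$ be an event, or $0$, followed by $h\geqslant j$ slots. We claim that
\begin{equation}\label{margin}
D-e\geqslant|Y|+\tfrac12\big(5(h-j)+1\big).
\end{equation}
Let $X$ be the sum of the $r_i$ that end after $e$. Each of them, except possibly $r_1$, is at least $\lambda$ times its number of slots. For $e=0$ the claim follows from $2D=X+|Y|+v$. If the other list ends before $e$, then $D-e=X+w_s$. Otherwise the other list has an entry $r$ straddling $e$, and $2(D-e)\geqslant(X-r+v)+|Y|+1$. This proves~(\ref{margin}).

Suppose the list of Step 2 has white vertices. Let $e$ be the last event dealt to one of them, or $0$ if there is none. If $t$ vertices lie between its pivot and $x$, then $h-j\geqslant\max(1,t)$ by our choice of colours. Its foot is at distance at least $D-e-t-3/2>|Y|$ from $y$, even after an exchange. The other white feet are further away. The walk reaches white pivots only after such a foot. So the ends of our chords are bivalent.

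Finally consider the region $w$ in case (a). If it is a host, its length is at least $\varepsilon d$, and all but $o(d)$ of its boundary is an arc of bivalent vertices. If the lower list is non-empty, Step 3 does not touch it. Its boundary then has a single pivot, or an arc of length at least $3$ with bivalent interior. In the remaining case it has one pivot. The formula $D-w=X+w_s$ then shows that only the last chord of Step 3 can reach it, and only if this pivot is black.
\end{proof}

\begin{prop}\label{dihedral}
Consider a sequence of data with $g=0$ and all $\gcd(\pi_j)=1$, in which $\pi_1$ and $\pi_2$ have at most one entry $1$ each. It is realizable in the following two cases.
\begin{enumerate}
\item[(i)] $\ell(\pi_3)=o(d)$.
\item[(ii)] The degree is odd. In each of $\pi_1$ and $\pi_2$ all odd entries but one are at least $\varepsilon d$. In $\pi_3$ the entries less than $6$ total $o(d)$, and the entries $\geqslant15$ other than the largest total at least $\varepsilon d$.
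\end{enumerate}
\end{prop}

\begin{proof}
Take $K=9$ in (i) and $K=6$ in (ii). In (i), by Lemma~\ref{giant}, we may assume $\max(\pi_3)\leqslant(1-\varepsilon)d$. Let $x$ be the largest odd valence, and $y$ the smallest odd valence of the other colour. If there are no further odd valences, apply Proposition~\ref{twoodd}. Otherwise list them with the smallest first. Their number is even. We build a dessin $\Gamma_1$ having them as its non-bivalent vertices.

At each stage there is an \emph{active} vertex on the boundary of the outer region. Let $s$ be the length of this region, and $m$ the smallest unused non-short entry. We start from a single vertex, with $s=0$, and keep $s<m$.
\begin{enumerate}
\item[A.] If the active vertex lacks at least two edges, add a loop at it. The loop either is a petal, or encloses the whole graph and creates a region of length $m$. In the second case the new $s$ is $m-s$.
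\item[B.] If it lacks one edge, join it by a path of $t$ edges to the next vertex. That vertex becomes active and receives a loop as in A. The parity of $t$ is dictated by the colours. Take $t\in\{3,4\}$, unless the loop is an enclosing one and its length $s'=m-s-t$ would be less than $2$. In that case take $s'\in\{2,3\}$, and increase it by $2$ if $t=0$ results. Then $t\geqslant-2$. A negative $t$ means that the new loop runs along the first $|t|$ edges of the old boundary.
\item[C.] If it is complete, a bivalent vertex of the right colour on the outer boundary becomes active.
\end{enumerate}
Petals are taken from the short entries. We use one whenever this is possible with new $s\leqslant m-7$, except that the very last loop must be an enclosing one.

The first loop needs care if the first valence is not $1$. If there is a short entry, that loop is a petal. Otherwise let $z$ be the smallest entry that is not a multiple of $\min(\pi_3)$. Use the smallest entries as petals as long as A applies and $s$ stays below $z$. Then use $z$ in place of $m$; if this is done by B, use the second rule for $s'$. Either way $0<s<m$ afterwards.

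From the first use of B on we have $2\leqslant s\leqslant m-2$, with one exception: B may give $s'=5$ when the next entry is $6$. Then $s'=1$ is also possible. Choose between the two so that $s=5$ when the active vertex is completed or the entries $6$ run out, whichever comes first. Hence C finds the vertex it needs, on the last enclosing loop or on the last path.

A negative $t$ occurs only if $s\geqslant m-3$. The last loop then has length at least $6$ in case (i). In case (ii) it has length at least $3$ and carries no other non-bivalent vertex, since all valences after the first are large. So the $|t|$ edges required are available.

The last loop has length $w$ with $2\leqslant w<m$. It has at most two non-bivalent vertices, at most two edges apart, and it has a bivalent vertex of each colour. Form a datum from $x$, $y$, the even valences, the unused regions and a region of length $w$. It has a region besides $w$, because $x\geqslant3$.

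We check that this datum satisfies (a) of Proposition~\ref{twoodd}. This is clear if no short entry is left. Suppose some are left. In case (ii) the datum contains the $(x-1)/2\geqslant\varepsilon d$ largest entries of $\pi_3$, which suffices. In case (i) every enclosing loop but the last has length at most $18$. So the regions used, except the last, total $o(d)$, and the last one has length $w+o(d)$. The new datum thus has degree $d-o(d)$, which again suffices.

Let $\Gamma_2$ realize it. Remove the outer region of $\Gamma_1$ and the region $w$ of $\Gamma_2$, and identify the two boundaries. By the last assertions of Proposition~\ref{twoodd}, a colour-preserving rotation or reflection keeps the non-bivalent vertices apart.
\end{proof}

\section{Spherical and Euclidean structures}\label{geom:sec}

Let $G$ be a non-cyclic finite rotation group. Its signature $(b_1,b_2,b_3)$ is $(2,2,c)$ if $G$ is dihedral. For the polyhedral groups $A_4$, $S_4$, $A_5$ it is $(2,3,3)$, $(2,3,4)$, $(2,3,5)$. Identify $S$ with $S^2/G$. A point of $S^2$ has \emph{type} $j$ if it lies over the $j$-th branching point.

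An entry $m\in\pi_j$ has \emph{angle} $\theta=m/b_j$. It is \emph{regular} if $\theta=1$, and \emph{fractional} if $\theta\notin\Z$. It is a \emph{defect} if it is coprime to $b_j$; when $b_j$ is not a prime power we only require it to be fractional. If $\gcd(\pi_j)=1$ then $\pi_j$ has a defect. If moreover $b_j$ is a power of a prime dividing $d$, it has two.

A realization amounts to a spherical metric with holonomy in $G$ and cone angles $2\pi\theta$, whose cone points develop to points of the right types. Formula~(\ref{RH}) becomes
\begin{equation}\label{GB}
2d/|G|=2-2g+\textstyle\sum(\theta-1).
\end{equation}

\paragraph{Footballs and triangles}
The developing map $z^\theta$ gives a \emph{football}. This is a cover of degree $|G|\theta$ whose only non-regular points have the same angle $\theta$ and develop to antipodal points.

Next take two fractional entries and points $u_1,u_2$ of their types on different axes. Let $u_3$ be either end of the axis of the product of the rotations by $2\pi\theta_i$ about the $u_i$. By Schwarz's theory of the hypergeometric equation~\cite{Sc} there is a \emph{triangle}. This is a cover of genus $0$ whose non-regular points are the two given ones and a third, of angle less than $2$, developing to $u_3$.

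Marking the second point of a football, or the third of a triangle, gives a piece of cost $0$. We refer to a triangle by the orders of its three rotations. In $S_4$ the symbol $2$ is a transposition and $2'$ a double transposition.

\paragraph{Pairs of large defects}
The next proof uses framed representations in the style of~\cite{FG,FaGu}, and the lift to $SU(2)$ used in~\cite{MP}.

\begin{prop}\label{pairs}
Consider a sequence of data with $g=o(d)$ and all $\gcd(\pi_j)=1$. Suppose that the non-regular entries total $o(d)$, apart from one or two pairs of defects of size at least $\varepsilon d$. Suppose that the angles in a pair differ by $o(d)$. Suppose that the first pair lies in one partition and the second, if present, outside it. If there is only one pair, assume that $d$ is even unless $G$ is $S_4$ or $A_5$; if moreover $G$ is dihedral, assume that $c\geqslant3$ and that the pair lies in $\pi_1$. Then the sequence is realizable.
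\end{prop}

\begin{proof}
Regard the fractional entries as punctures of a sphere. A \emph{framing} is a choice of points $u_i$ of the right types such that the rotations $g_i$ by $2\pi\theta_i$ about them have product $1$. It gives a \emph{position} in $S^2$ to each lift of a puncture to the universal cover. An arc between punctures is \emph{good} if its ends have distinct positions. Arcs between different partitions are always good.

\step{Step 1: the framing.}
For any $u_i$ the product of the $g_i$ lies in $[G,G]$, because the three partitions have the same sum. The following facts are checked directly. If $G$ is polyhedral, take one defect with $b_j=3$ and one with $b_j\neq3$. The product of their rotations can be any non-trivial element of its coset modulo $[G,G]$. If $G$ is dihedral, defects from $\pi_1$ and $\pi_2$ give any element of their coset. So two such defects complete any choice at the other punctures to a framing. For $A_5$ the other rotations must have non-trivial product, which is easily arranged.

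If there is only one pair $v,v'$, we choose two more defects $w,w'$.
\begin{itemize}
\item If $G$ is dihedral, $w\in\pi_2$ and $w'\in\pi_3$.
\item If $G$ is polyhedral and $v$ has $b_j\neq3$, then $w$ and $w'$ lie in the two other partitions, and $w'$ has $b_j=3$.
\item If $G$ is polyhedral and $v$ has $b_j=3$, then $w\in\pi_1$ and $w'\in\pi_3$. For $A_4$ we take instead a second defect of $\pi_1$ as $w'$.
\end{itemize}
In all cases we can choose $g_v$ and $g_w$ with product of order at least $3$. We complete the framing by means of $v'$ and $w'$, or of $v'$ and a second defect of $\pi_2$ if $G$ is dihedral.

\step{Step 2: good arcs.}
Call a polygon \emph{good} if its sides are good and three consecutive corners have distinct positions.

With one pair, draw a loop at $v$ around $w$ and a loop at $v'$ around $w'$. Both are good. The annulus between them has holonomy $h$ of order at least $3$ along the first loop. Winding an arc from $v$ to $v'$ around that loop, we make the position of $v'$ different from $u_v$ and $hu_v$. This arc cuts the annulus into a good polygon.

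With two pairs, we first join the two members of each pair by disjoint good arcs. A bad arc becomes good when rerouted around a puncture whose rotation moves every point of the relevant type. For the arc drawn first, a suitable defect of another partition has this property. If both pairs lie in single partitions, a defect of the third partition serves for the arc drawn second. (For $A_4$, a pair in $\pi_1$ is treated last.) Now complete the two arcs to a tetrahedral graph. Its faces are good polygons.

We subdivide the good polygons. Let $A,B,C$ be the three distinguished corners of one of them. Add the $g$ handles at the corner $A$ of one polygon. Give both loops of each handle the same holonomy, one that moves $A$, and cut along them. An inner puncture is cut off by a good loop at $A$ or $C$. If both lie on its axis we use $B$ instead, and then $A$ and the two halves of $B$ have distinct positions. So the polygon stays good.

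When no puncture is left, we triangulate the polygon by good diagonals. If some position occurs only once, join that corner to all the others. Otherwise cut off a corner whose neighbours have distinct positions, and repeat.

\step{Step 3: a first metric.}
Map each triangle to the round disc having its three positions on the boundary in positive order. Map each once-punctured monogon to a sector of a round disc centred at the position of its puncture. Along each arc, insert a crescent between the two circular arcs that its two sides have received.

Inserting a slit sphere along a good arc raises the angle at each end by $1$. Doing this along radii of the monogons, we give their punctures the required angles. For each non-regular entry of integer angle, insert two slit spheres along an arc at a point $v$ of the first pair. With two pairs, use an arc between different partitions. In these spheres join $v$ by a good arc to a regular point of the required type, and insert spheres along this new arc.

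All angles are now correct, except those of the pairs. These are $o(d)$ and are correct modulo $\Z$.

\step{Step 4: the large angles.}
Suppose that the missing amounts have even sum. With one pair we supply them by inserting spheres along the two loops and the arc $vv'$. With two pairs each amount is less than the sum of the other three, so we can supply them along the edges of the tetrahedral graph. By~(\ref{GB}) the result realizes the datum.

It remains to arrange the parity. If $G$ is dihedral with $c$ odd, it holds by~(\ref{GB}), because the degree of the first metric is congruent to $d$ modulo $2$. In the other cases, a vector field with one zero of index $2-2g$ lifts the holonomy to $SU(2)$. The lift around a cone point is $\exp(\pi(\theta_i-1)u_i)$, where $u_i$ is viewed as a unit imaginary quaternion. The product of these lifts is $1$. Replace $u_i$ by $-u_i$ at a defect of $\pi_1$. This gives another framing with the same holonomy, and it changes the sign of one factor. So the missing amounts have even sum for one of the two framings.
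\end{proof}

\paragraph{Euclidean structures}
Here we count lattice points, following Thurston~\cite{Thu}. We use a classical consequence of the circle method~\cite{Ma,HB}. Let $Q$ be a non-degenerate rational quadratic form in at least four variables, positive on an open cone, and fix a coset of a lattice and an integer $C\geqslant1$. Consider the integers $d$ such that, for every prime $l$, the equation $Q=d$ has an $l$-adic solution in the coset with gradient not divisible by $lC$. \emph{All such $d$ that are large enough are values of $Q$ at points of the coset inside the cone.}

\begin{prop}\label{flat}
Let $(a_1,a_2,a_3)$ be $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. A sequence of admissible data is realizable if the entries of $\pi_j$ different from $a_j$ are the same for all its terms.
\end{prop}

\begin{proof}
Put $N=a_3$, $\zeta=e^{2\pi i/N}$ and $\calO=\Z[\zeta]$. Then $S=\C/G$ with $G=\calO\rtimes\langle\zeta\rangle$, and we define types and angles as before. Let $f\geqslant3$ be the number of fractional entries. If $g=0$ and $f=3$, then $\sum(1-\theta)=2$ forces $\pi_j=\pt{a_j^*,1}$, which is not admissible. So $2g-2+f\geqslant2$.

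There is a flat metric with the required angles and with linear holonomy $\chi$ in $\langle\zeta\rangle$. This is clear for $g=0$. For $g\geqslant1$, the only empty strata of primitive $N$-differentials of finite area are $\emptyset$ and $(1,-1)$ in genus one~\cite[Th\'eor\`eme~1.3]{GT2}.

Let $V$ be the vector space of affine representations with linear part $\chi$, together with a fixed point $u_i$ of the holonomy around each cone point. Moving the vertices of a triangulation shows that flat metrics with the required angles fill a non-empty open cone of $V$. Let $Q$ be the signed area divided by the area of $\C/G$. Call a point of $V$ \emph{integral} if its holonomy lies in $G$ and the $u_i$ have the right types. An integral point of the cone gives a cover of degree $Q$.

Integral points exist. Indeed, choose the generators in $G$ and the $u_i$ of the right types. As before, the relator lies in $[G,G]=(1-\zeta)\calO$. We can cancel it by translating the $u_i$ by elements of $\calO$, since the local values $\chi_i$ generate $\langle\zeta\rangle$. The integral points thus form a coset of a lattice. Fix one, $x_0$, in the cone. The partition $\pi_3$ shows that $d\equiv Q(x_0)\pmod N$.

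Modulo its kernel, $Q$ is $N$ times the Hermitian intersection form on the first cohomology twisted by $\chi$. This has complex dimension $2g-2+f\geqslant2$. At a prime $l\nmid N$ the form is unimodular by Poincar\'e duality, so it takes every value at a point with unit gradient.

For $l\mid N$, take defects $i,k$ in $\pi_1,\pi_2$ if $N=6$, and in $\pi_2,\pi_3$ otherwise. For $N=3,4,6$ put respectively $\tau=\sqrt{-3}$, $1+\sqrt{-1}$, $2\sqrt{-3}$. Choose a fundamental polygon with consecutive vertices $q_0,u_i,q_1,u_k,q_2$, where the two rotations take $q_0$ to $q_1$ and $q_1$ to $q_2$. Move $q_1$ by $\tau y$ with $y\in\calO$, keeping $q_0$ and $q_2$ fixed. Then $u_i$ and $u_k$ move by elements of $\calO$. The area changes by
\[
\pm\operatorname{Im}\big(\overline{\tau y}\,(u_i-u_k)\big)\pm\tfrac14(\cot\pi\theta_i+\cot\pi\theta_k)|\tau y|^2 .
\]
So $Q/N$ changes by $\pm\det(y,\kappa)+m|y|^2$, the determinant being taken in a basis of $\calO$. Here $\kappa=\overline\tau(u_i-u_k)\in\calO$ is prime to $N$, and $m$ is an integer, equal to $\pm2$ if $N=6$.

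If $l$ ramifies in $\calO$, restrict $y$ to the prime above $l$. In all cases the linear term is now non-zero modulo $l$, and the quadratic term is divisible by $l$. By Hensel's lemma $Q$ takes every value in $Q(x_0)+N\Z_l$, with gradient of bounded valuation.
\end{proof}

\section{Statement and reduction to a congruence}\label{statement:sec}

\begin{thm}\label{main}
There exists $d_0$ such that every admissible candidate branch datum $(g\cdot T,S,d,n;\pi_1,\ldots,\pi_n)$ with $d\geqslant d_0$ is realizable.
\end{thm}

By~\cite{LS} it is enough to show that every sequence of admissible data with $n=3$ and $d\to\infty$ is realizable. Fix such a sequence. We use the prime number theorem for arithmetic progressions without further mention.

The map $z^e$ with all its points over $0,1,\infty$ marked is a piece of cost $e+1$. By Theorem~\ref{glue} we may therefore assume $g=o(d)$.

Let $\rho_{j,m}$ be the limit of the fraction of $d$ contributed by the entries of $\pi_j$ equal to $m$. Call $m$ \emph{abundant} in $\pi_j$ if $\rho_{j,m}>0$. Let $a_j$ be the smallest abundant entry, or $\infty$ if there is none. Put
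\[
B_j=\textstyle\sum_m\rho_{j,m},\qquad L_j=\sum_m\rho_{j,m}/m=\lim\ell(\pi_j)/d .
\]
By~(\ref{RH}) we have $\sum L_j=1$, so $\sum1/a_j\geqslant1$.

Suppose that the $a_j$ form one of the triples of Proposition~\ref{flat}. Then the entries $m\neq a_j$ total $o(d)$, and
\begin{equation}\label{curv}
\textstyle\sum_{m>a_j}(m/a_j-1)=\sum_{m<a_j}(1-m/a_j)+2g-2 .
\end{equation}
For $h$ prime to $6$, multiplication by $\pm h$ induces a Latt\`es map of degree $h^2$ with partitions $\pt{a_j^*,1}$. By Gauss' three-square theorem, every number $24k+3$ is a sum of three such squares. So every integer $\geqslant26$ is a sum of at most $26$ of them. If $g\to\infty$, these maps with their three simple points marked give pieces of bounded cost and of any degree between $26$ and $d/3$. Then Theorem~\ref{glue} applies. If $g$ is bounded and there are boundedly many entries $m<a_j$, then Proposition~\ref{flat} applies.

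Up to reordering, we are left with the triple $(2,2,\infty)$ and with the following situations.
\begin{enumerate}
\item[(A)] $a_3=1$. We put $P=d$. Let $M$ be the greatest common divisor of the abundant entries of $\pi_1$ and $\pi_2$, or $0$ if there are none.
\item[(B)] $(a_1,a_2,a_3)$ is the signature $(b_1,b_2,b_3)$ of a non-cyclic finite group $G$. We put $P=d$ and $M=|G|$.
\item[(C)] The $a_j$ form a Euclidean triple, $g$ is bounded, and the number $P$ of entries $m<a_j$ tends to infinity. One of these entries, $u$, occurs at least $\varepsilon P$ times in its partition. Replacing the corresponding $a_j$ by $u$ gives a triple $(b_1,b_2,b_3)$. If $u>1$ this is the signature of a finite group $G$, and we put $M=|G|$. If $u=1$ we arrange $b_3=1$ and put $M=\gcd(b_1,b_2)$.
\end{enumerate}
An entry is \emph{light} if it is $o(P)$, and \emph{heavy} if it is at least $\varepsilon P$. Among unboundedly many entries, any bounded number can be chosen light.

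\paragraph{Adjusting the degree}
Assume $M>0$. If $G$ is defined, the \emph{basic piece} is $S^2\to S^2/G$. Otherwise the basic pieces are the maps $z^a$, using an abundant entry $a$ of $\pi_1$ or $\pi_2$, with the other pole marked. We fix finitely many such $a$ with greatest common divisor $M$. The \emph{stock} consists of the values used by the basic pieces, together with the $a_j$ in situation (C).

A piece, possibly empty, is \emph{economical} if its degree $e$ is at most $(1/2-\varepsilon)d$ and it leaves enough stock unused. This means $\varepsilon d$ copies of each abundant value of the stock and, in (C), unboundedly many copies of $u$. Footballs and triangles on light entries are economical pieces.

\begin{lemma}\label{ballast}
The sequence is realizable if it has an economical piece of cost at most $g$ with $\gcd(d-e,M)=1$.
\end{lemma}

\begin{proof}
Every large multiple of $M$ up to $\varepsilon d$ is the degree of a piece of cost $0$ made of unused stock. In (A) and (B), take a disjoint union of basic pieces. In (C), take boundedly many basic pieces, each composed with a Latt\`es map. Add such a piece so that the complementary degree is a prime, and apply Theorem~\ref{glue}.
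\end{proof}

This proof uses only the presence of the stock, not admissibility. So it also applies to the auxiliary data constructed next.

\paragraph{Splitting off a datum}
Let $n_j(t)$ be the maximum of $\sum\sigma_m/m$ subject to $0\leqslant\sigma_m\leqslant\rho_{j,m}$ and $\sum\sigma_m\leqslant t$. It is concave on $[0,\infty)$, and equals $L_j$ for $t\geqslant B_j$. A \emph{twin} of an entry is another entry of the same partition that is at least as large.

\begin{lemma}\label{split}
In situation (B) or (C), let $Z$ and $Z'$ be bounded families of entries. Suppose that their common heavy entries have distinct twins outside $Z\cup Z'$. If $Z\neq Z'$, suppose that $b_k\geqslant3$ for some $k$ and that $Z$ and $Z'$ agree in $\pi_k$. If $G$ is dihedral, suppose that both contain a heavy entry. Then one of the following holds.
\begin{enumerate}
\item We are in (B), and the non-regular entries other than $Z$, $Z'$ and the twins total $o(d)$. Each twin exceeds its entry by $o(d)$. The sums of the angles in $Z$ and in $Z'$ differ by $o(d)$.
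\item One of the families, say $Z$, has the following property. Fix $j_0$. Fix an integer $q_0$ that is congruent modulo $b_j$ to the sum of $Z\cap\pi_j$ for both $j\neq j_0$. Then there is a datum $X$ of genus $0$ and degree $q\equiv q_0\pmod M$, with $\varepsilon d\leqslant q\leqslant(1/2-\varepsilon)d$. It consists of $Z$, of further entries of $\calD$, and of one extra entry $\mu$ in the $j_0$-th partition. It both uses and leaves a positive proportion of each value of the stock.
\end{enumerate}
In case 2, if $Z$ has a heavy entry, $\mu$ can be taken bounded. The only possible exception is in (B) with $G$ dihedral, when $\pi_1$ and $\pi_2$ contain no heavy entry of $Z$ and no abundant entry besides $2$.
\end{lemma}

\begin{proof}
Call \emph{surplus} the number of entries minus the degree. We need surplus $2$. Merging an entry of the $j_0$-th partition into $\mu$ lowers the surplus by $1$. Values outside the stock will be taken in multiples of $12M$ copies.

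In (C), by~(\ref{curv}), one of the families carries at most half of the left-hand side, up to $o(P)$. Add to it the entries $m<a_j$, sparing a small proportion of the copies of $u$. Fill up with copies of $a_j$, and boundedly many of $u$, to a degree $q$ close to $d/4$. The surplus tends to infinity and is $o(d)$, so merging copies of $a_{j_0}$ brings it to $2$. For a bounded $\mu$, add the entries $m<a_j$ gradually, starting with $u$, and stop as soon as the surplus is at least $2$.

In (B), let $\xi_j$ and $\xi_j'$ be the limit fractions of $\pi_j$ occupied by $Z$ and $Z'$. Then $B_j\leqslant1-\xi_j-\xi'_j$. Put
\[
\Phi(t)=\textstyle\sum_j n_j(t-\xi_j)-t,
\]
and define $\Phi'$ likewise. If all $\xi_j$ and $\xi_j'$ are less than $1/2$, concavity gives
\[
n_j(\tfrac12-\xi_j)+n_j(\tfrac12-\xi_j')\geqslant L_j .
\]
Equality holds only if $n_j$ is linear on $[0,1-\xi_j-\xi_j']$. So either case 1 holds or, say, $\Phi(1/2)>0$. If instead, say, $\xi_j'\geqslant1/2$, then $j\neq k$ and $n_j(1/2-\xi_j)=L_j$. The other two terms fall short of their $L_i$ by at most $1/4$ and $1/6$, so again $\Phi(1/2)>0$.

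All the $n_j$ have slope at most $1/2$. So $\Phi\leqslant0$ at $t=\max\xi_j$, and $\Phi$ does not increase once some $t-\xi_j$ exceeds $B_j$. Hence $\Phi(t)>0$ for some $t<1/2$ with $0<t-\xi_j<B_j$ for all $j$.

Call \emph{share} a number $t<1/2$ together with finitely many numbers $0<\sigma_{j,m}<\rho_{j,m}$, including those with $m=b_j$, such that $\xi_j+\sum_m\sigma_{j,m}=t$ for all $j$. We have found a share whose surplus $\sum\sigma_{j,m}/m-t$ is positive. Select entries in these proportions, and use copies of $b_j$ to make two of the sums exactly $q$. These two partitions have at most $(1-\varepsilon)q$ entries in all. So we can reach surplus $2$ by merging, and still keep $\varepsilon d$ copies of $b_{j_0}$.

If $Z$ has a heavy entry and we are not in the exceptional case, there are also shares of negative surplus, with $t$ close to $\max\xi_j$. By convexity some share has surplus zero. The corresponding selection has surplus $o(d)$. A basic piece has surplus $2$. So we reach surplus $2$ by adding or removing $o(d)$ basic pieces and merging at most once.
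\end{proof}

If $X$ is realizable, marking $\mu$ makes it an economical piece of cost $0$. Applying Lemma~\ref{ballast} first to $X$ and then to $\calD$, we get:
\begin{equation}\label{twice}
\textit{if $q$ and $d-q$ are both prime to $M$, the sequence is realizable.}
\end{equation}

\section{Realizability in large degree}\label{proof:sec}

We now prove Theorem~\ref{main} by going through the remaining situations.

\paragraph{Many entries equal to 1}
Assume (A), or (C) with $u=1$. If $g\geqslant1$ in (A), apply Theorem~\ref{glue} to $z^e$ with both poles marked. So let $g=0$ in (A).

\step{Case 1:} \emph{$M$ is neither $1$ nor a prime power.}
Then we are in (A), with $M=0$ or $M\geqslant6$. The entries less than $6$ of $\pi_1$ and $\pi_2$ total $o(d)$. If the entries $\geqslant15$ total at least $\varepsilon d$ in both, Proposition~\ref{cyclic} applies.

Otherwise they total $o(d)$ in, say, $\pi_1$. Then $0<M<15$, so $M$ has two prime factors. Hence one or two entries of $\pi_1$ have a sum $\sigma$ prime to $M$. Fewer than $M$ other entries $a$ of $\pi_1$ have sum congruent to $d-\sigma$ modulo $M$. They are light, and Lemma~\ref{ballast} applies to the union of the maps $z^a$, each with a marked pole.

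\step{Case 2:} \emph{$M$ is $1$ or a power of a prime $r$.}
By Lemma~\ref{ballast} we may assume $M>1$ and $r\mid d$. Say $\pi_1$ has an abundant entry $a$, and let $x$ be its smallest entry not divisible by $r$. It has a twin. In (C), apply Lemma~\ref{split} with $Z=Z'=\{x\}$ and $j_0=2$, and then~(\ref{twice}).

In (A), put $\xi=\lim x/d<1/2$. If $\xi<\rho_{3,1}$, apply Lemma~\ref{ballast} to $z^x$. A light non-multiple of $r$ in $\pi_2$ serves equally well. So assume $\rho_{3,1}\leqslant\xi$ and $L_2<1/2$. Since $L_1\leqslant1/2-\xi$, we get $B_3\geqslant L_3>\xi$.

Put $\Phi(t)=n_1(t-\xi)+n_2(t)+n_3(t)-t$ and $t_0=\xi+B_1/2\leqslant1/2$. Since $n_3$ is not linear on $[0,1]$,
\[
\Phi(t_0)>L_1/2+t_0(1-L_1)-t_0\geqslant0 .
\]
Moreover $\Phi$ does not increase beyond $B_3$. Define shares as in the proof of Lemma~\ref{split}, including the whole stock, but only require $\sum_m\sigma_{2,m}<t$ in the second partition. Some share has positive surplus. Some share has negative surplus: take $t$ close to $\xi$, very little of $\pi_2$, and some entries of $\pi_3$ other than $1$. So some share has surplus zero.

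Select entries accordingly. Equalize the sums by means of entries $1$ in $\pi_3$ and an extra entry $\mu$ in $\pi_2$. Adding an entry $a$ to $\pi_1$ and $a$ entries $1$ to $\pi_3$ raises the surplus by $1$. After adding or removing $o(d)$ of these, we have a datum of genus $0$ and degree $q\equiv x\pmod r$. Now~(\ref{twice}) applies.

\paragraph{The triple $(2,2,\infty)$}
Here $\pi_1$ and $\pi_2$ consist of entries $2$, up to a total of $o(d)$, and $\ell(\pi_3)=o(d)$. By Theorem~\ref{short} we may assume $\ell(\pi_3)\geqslant3$. We apply Theorem~\ref{glue} directly. Recall that the Chebyshev polynomial of degree $e$ realizes $(\pt{1,2^*},\pt{1,2^*},\pt e)$ for odd $e$, and $(\pt{1,1,2^*},\pt{2^*},\pt e)$ for even $e$.

\step{Case 1:} \emph{$g=0$.}
By Proposition~\ref{dihedral} we may assume that $\pi_1$ has two entries $1$. Chebyshev polynomials with marked pole then give pieces of cost $0$ and of any even degree up to $\varepsilon d$. This settles odd $d$.

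For even $d$, let $z$ be the smallest odd entry of $\pi_3$. If $z\leqslant(1/2-\varepsilon)d$ and there is a third entry $1$, add the Chebyshev polynomial of degree $z$ with one simple point marked.

If $z\geqslant d/2-o(d)$, all entries of $\pi_3$ but two total $o(d)$. Let $y$ be the smallest odd entry of $\pi_2$, and put $i=\min(\ell(\pi_3)-2,(y-1)/2)$. By~(\ref{faces}), $\pi_1$ has at least $y-2i$ entries $1$. Use these, the entry $y$, the $i$ smallest entries of $\pi_3$ and a marked region. Lemma~\ref{giant} gives such pieces in every odd degree between $d/20$ and $d/10$.

It remains to treat even $d$ when the only entries $1$ are two entries of $\pi_1$, and $\max(\pi_3)\leqslant(1-\varepsilon)d$. For this we adapt the proof of Proposition~\ref{dihedral}(i), whose hypothesis on the entries $1$ serves only to put at most one of them in $\Gamma_1$. Reserve for $\Gamma_2$ one entry $1$ of $\pi_1$ and one odd entry of $\pi_2$, which is at least $3$. Start $\Gamma_1$ with the other entry $1$. The proof then applies unchanged.

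\step{Case 2:} \emph{$g\geqslant1$.}
For odd $d$, use the dihedral covers $(\pt{2^*},\pt{2^*},\pt{e/2,e/2})$ with both poles marked. For even $d$, let $x$ be the smallest odd entry of $\pi_1$ and $\pi_2$, say in $\pi_1$. If $x=1$ or $g\geqslant2$, use Chebyshev polynomials of odd degree with two or three marked points.

Otherwise~(\ref{faces}) gives $\ell(\pi_3)\geqslant2(x-2)$. So the array $\gamma$ of the $(x-1)/2$ smallest entries of $\pi_3$ totals at most $d/3$. Consider
\[
(\pt{x,2^*},\ \pt{1,2^*},\ \gamma\cup\pt\mu),
\]
with $1$ and $\mu$ marked. Choose $\mu\in[d/20,d/10]$ so that the complementary degree is prime. If $\min(\gamma)\geqslant6$, we also ask that neither of $\mu$ and $\min(\gamma)$ divide the other. When $\min(\gamma)$ is unbounded, this is possible by the Brun-Titchmarsh inequality. The datum is realizable by Lemma~\ref{giant} if $\gamma$ totals $o(d)$, and by Proposition~\ref{twoodd} with $K=6$ otherwise.

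\paragraph{A finite group, even degree}
From now on we are in (B), or in (C) with $u>1$. First let $d$ be even, and let $x$ be the smallest odd entry of $\pi_1$. It has a twin.

\step{Case 1:} \emph{$G$ is dihedral or $S_4$.}
Let $y$ be the smallest odd entry of $\pi_2$ if $G$ is dihedral, and of $\pi_3$ if $G=S_4$.

Suppose $G$ is dihedral and $x,y$ are light. Lemma~\ref{giant} gives pieces $(\pt{x,2^*},\pt{y,2^*},\pt{c^*,\mu})$, with $\mu$ marked, of degree $o(P)$ in any odd class modulo $M$. So Lemma~\ref{ballast} applies.

Otherwise apply Lemma~\ref{split} to $Z=Z'=\{x,y\}$, with $j_0$ the remaining index. In its case 2, $q$ is odd and its residues modulo the odd primes dividing $M$ are free, so~(\ref{twice}) applies. In its case 1, Proposition~\ref{pairs} applies. Indeed~(\ref{GB}) shows that there is at least one heavy pair, and that there are two if $c=2$.

\step{Case 2:} \emph{$G$ is $A_4$ or $A_5$.}
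Suppose that for some $j\in\{2,3\}$ either $b_j\mid d$ or $\pi_j$ has unboundedly many defects. Then $\pi_j$ has a family $W$ whose sum is congruent to neither $0$ nor $d$ modulo $b_j$. It consists of the smallest defect, which has a twin, or of one or two light defects. Conclude as in Case 1, with $Z=Z'=\{x\}\cup W$.

Otherwise $d$ is prime to $b_2b_3$. If $\pi_1$ has two light defects, they give a $(2,2,2)$ triangle. Its degree is odd and divisible by $b_2$ and $b_3$, so Lemma~\ref{ballast} applies. If not, there are boundedly many fractional entries. This is treated in the last paragraph.

\paragraph{A finite group, odd degree}
We need a piece of even degree $e$ with $e\not\equiv d$ modulo each odd prime dividing $M$. Let $r$ be an odd prime dividing $b_j$ and $d$. A football on a light non-multiple of $r$ in $\pi_j$ has even degree, not divisible by $r$. For $A_5$ its degree is divisible by the other odd prime. So if $M$ has at most one odd prime factor, or if $G=A_5$, we may assume:
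\begin{enumerate}
\item[$(*)$] there is an odd prime $r\mid\gcd(d,M)$ such that all non-multiples of $r$ in the partitions with $r\mid b_j$ are heavy.
\end{enumerate}
Let $z$ be the smallest of these non-multiples. It has a twin.

\step{Case 1:} \emph{$G$ is dihedral.}
If $\pi_1$ has two light odd entries $x,x'$, Lemma~\ref{giant} gives pieces $(\pt{x,x',2^*},\pt{2^*},\pt{c^*,\mu})$ in any even class modulo $M$. The same goes for $\pi_2$. This covers (C) with $c=6$. If $g\geqslant1$, use a dihedral cover with both poles marked. So assume that neither happens.

If $c$ is not a prime power, we are in (B) and Proposition~\ref{dihedral}(ii) applies. Indeed either $c\geqslant15$, or $c$ has a single odd prime factor and $\pi_3$ has two heavy entries by $(*)$.

Now let $c$ be a power of $r$. Take odd entries $x\in\pi_1$ and $y\in\pi_2$. Suppose first that we are in (B), that $x$ or $y$ is light, say $x$, and that $2$ is the only abundant entry of $\pi_1$ and $\pi_2$. Use the triangle on $z$ and $x$ with its marked point in $\pi_1$. Its degree is even, congruent to $z$ modulo $r$, and equal to $z+o(d)$. It is economical, because for $\xi=\lim z/d<1/2$ and $j=1,2$ we have
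\[
\rho_{j,2}=2L_j\geqslant1-2L_3\geqslant1-\tfrac23(1-2\xi)>\xi .
\]

Otherwise apply Lemma~\ref{split} to $Z=\{z,x\}$ and $Z'=\{z,y\}$. In its case 1, Proposition~\ref{pairs} applies with two pairs, because $L_3>0$ forces $x$ and $y$ to be heavy. In its case 2, say for $Z$, take $j_0=1$, $q$ even and $\mu$ bounded. The other odd entries of $X$ in $\pi_1$ are $x$ and an even number of further ones, so $\mu$ is odd. The football on $\mu$ is a piece of $X$ of degree $c\mu$, an odd multiple of $r$. Since $q\equiv z\pmod r$, Lemma~\ref{ballast} realizes $X$, and then $\calD$.

\step{Case 2:} \emph{$G=S_4$.}
If $\pi_1$ or $\pi_3$ has two light defects, use a $(2,2,3)$ or $(4,4,3)$ triangle.

If $\pi_3$ has unboundedly many entries congruent to $2$ modulo $4$, let $v$ be the smallest. Take defects $x\in\pi_1$ and $y\in\pi_3$. Argue as at the end of Case 1, with $Z=\{z,x,v\}$ and $Z'=\{z,y,v\}$, putting $\mu$ in the partition of $x$ or of $y$. To realize $X$, use the $(2,2',4)$ or $(4,2',2)$ triangle on $\mu$ and $v$. Its degree is an odd multiple of $3$.

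\step{Case 3:} \emph{$G=A_4$.}
Suppose $\pi_1$ has unboundedly many defects, and let $x$ be a light one. Apply Lemma~\ref{split} to $Z=Z'=\{x,z\}$, with $j_0$ the remaining index. Its case 1 is impossible, since $\pi_{j_0}$ has heavy defects by $(*)$. The degree of $X$ is prime to $6$, so $X$ is realizable. Its union with a $(2,2,2)$ triangle on two further light defects, set aside beforehand, is the required piece.

\step{Case 4:} \emph{$G=A_5$.}
Suppose $\pi_i$ has unboundedly many defects. For each $j\neq i$ with $b_j\mid d$, take a $(b_i,b_i,b_j)$ triangle on two light ones. Its degree is even and not divisible by $b_j$. If $i=1$, it is divisible by the other odd prime. If $i\neq1$, correct the residue modulo $b_i$ afterwards by a light football, if necessary.

\paragraph{Boundedly many fractional entries}
The only possibility left is that $G$ is polyhedral and there are boundedly many fractional entries. Moreover either $d$ is even, prime to $b_2b_3$ and $G\neq S_4$, or $d$ is odd and $(*)$ holds. We choose a piece as follows.

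If $d$ is odd and $G=A_4$, take the football on $z$. There are at least four defects of angle no smaller than that of $z$.

In the other cases put $w_1=x$ if $d$ is even, and $w_1=z$ if $d$ is odd. Let $w_2$ be the defect of smallest angle in the two other partitions. If $G=A_5$ and $15\mid d$, let $w_2$ be instead the smallest defect of the other partition with $b_j$ odd. Take a triangle on $w_1$ and $w_2$ whose marked point lies in the partition $\pi_j$ of $w_2$. Its orders are one of
\[
(2,3,3),\quad(2,5,5),\quad(3,2,2),\quad(3,4,4),\quad(3,5,5),\quad(5,2,2),\quad(5,3,3).
\]
For $A_5$ and odd $b_j$, choose the end of the third axis so that $e\not\equiv d\pmod{b_j}$. Modulo each $b_i$, the degree $e$ is the sum of the non-regular local degrees over the $i$-th branching point. Hence $\gcd(d-e,M)=1$ in all cases.

Let $E$ be the sum of the fractional angles of $\calD$, and $I$ the sum of $\theta-1$ over its integer angles. Let $\Theta$ be the sum of the fractional angles used by the piece, and $\theta_0$ the angle of its marked point. By~(\ref{GB}),
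\[
d=\tfrac12|G|(E+I)+o(P),\qquad e=\tfrac12|G|(\Theta+\theta_0)+O(1).
\]
For a triangle, $E\geqslant2\Theta$ and $\theta_0<2$. For the football, $E\geqslant4\Theta$ and $\theta_0=\Theta$.

If $\Theta=o(P)$, the piece is clearly economical. Otherwise, note that the unused non-regular entries of $\pi_j$ total at most $b_j(E-\Theta)+2b_jI$. Since $|G|/2\geqslant2b_j$, the regular entries of $\pi_j$ exceed the needs of the piece by a total of at least
\[
(\tfrac12|G|-b_j)(E-\Theta)-\tfrac12|G|\theta_0-o(P)\geqslant3\Theta-o(P).
\]
So the piece is economical, and Lemma~\ref{ballast} applies, unless $e=d/2-o(d)$.

In that last case we are in (B), $I=o(d)$, and the above inequality for $E$ is an equality up to $o(d)$. The heavy entries then form one or two pairs as in Proposition~\ref{pairs}, so the sequence is realizable. Theorem~\ref{main} is proved.\qed

\end{document}
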